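\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\title{The free factors of free profinite groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a free factor of a free profinite group of finite rank need not be free, and that the Grushko decomposition of a finitely generated profinite group is not unique. The free profinite group of rank $n$ is a free profinite product of exactly $k$ indecomposable groups if and only if $k=n$ or $2\le k\le n-2$. For a wide class of accessible groups $G$ we deduce that $\widehat G$ has a unique decomposition if and only if the free part of $G$ has rank at most $3$.
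\end{abstract}

\section{Introduction}

By the theorems of Grushko and Kurosh, a finitely generated group is a free product of finitely many freely indecomposable groups, and these are unique up to isomorphism and order. To read this decomposition from the finite quotients of the group, one would like the same uniqueness for free profinite products.

De Bessa, Porto and Zalesskii \cite{BPZ} consider a class $\A$ of finitely generated residually finite accessible groups. Its defining condition is that the completions of the one-ended pieces fix a vertex whenever they act on a profinite tree with finite edge stabilizers. They show that two groups in $\A$ with isomorphic profinite completions have matching Grushko decompositions, and that $G\in\A$ is a free product if and only if $\widehat G$ is a free profinite product. The decompositions that they compare both come from abstract groups. The underlying question about profinite groups is the following.

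\begin{question}\label{q1}
Is the decomposition of a finitely generated profinite group, and in particular of a profinite completion, into freely indecomposable factors unique?
\end{question}

Fixed point arguments locate the one-ended factors. They say nothing about the free part, which leaves the basic case.

\begin{question}\label{q2}
Is every free factor of the free profinite group $\widehat F_n$ free?
\end{question}

For pro-$p$ groups both answers are positive, by the subgroup theorems of Herfort--Ribes \cite{HR} and Mel'nikov \cite{Me2}. The answer to Question \ref{q2} is also positive for closures of finitely generated subgroups of $F_n$. Indeed, if such a closure is a free factor of $\widehat F_n$, then the subgroup is a free factor of $F_n$ (Puder--Parzanchevski \cite{PP}; see also \cite{W,GJ}). Jaikin-Zapirain, Souza and Zalesski \cite{JSZ} study the detection of free products and free factors for graphs of virtually free groups with virtually cyclic edge groups. In the other direction, Lucchini \cite{Lu} showed that the number of generators is not additive under free profinite products. It is also well known that $\widehat F_n$ has non-free retracts, such as $\Z_p$, but $\Z_p$ is not a free factor.

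We answer both questions in the negative and determine when uniqueness fails. Call a profinite group \emph{indecomposable} if it is non-trivial and is not a free profinite product of two non-trivial groups. A \emph{Grushko decomposition} is a decomposition as a free profinite product of finitely many indecomposable groups. Two of them are \emph{equivalent} if their factors agree up to isomorphism and order.

\begin{thm}\label{main}
Let $n\ge1$. The group $\widehat F_n$ has a Grushko decomposition with exactly $k$ factors if and only if $k=n$ or $2\le k\le n-2$. If $k=n$, then all the factors are isomorphic to $\widehat\Z$. If $2\le k\le n-2$, then there are $2^{\aleph_0}$ inequivalent decompositions with $k$ factors, in which every open subgroup of every factor is indecomposable.
\end{thm}

Thus for every $n\geq 4$ one has $\widehat F_n=A\amalg B$, where $A$ and $B$ are indecomposable and not free. Theorem \ref{main} accounts for all failures of uniqueness for completions of groups in $\A$.

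\begin{thm}\label{completion}
Let $G\in\A$ have Grushko decomposition $G=G_1*\cdots*G_s*F_n$, where no $G_i$ is infinite cyclic. The Grushko decompositions of $\widehat G$ are, up to equivalence, exactly those obtained by adjoining $\widehat G_1,\ldots,\widehat G_s$ to a Grushko decomposition of $\widehat F_n$. In particular $\widehat G$ has a unique Grushko decomposition if and only if $n\le3$.
\end{thm}

By Stallings' theorem, a finitely generated torsion-free group that is virtually a free product is a free product. Weigel and Zalesskii \cite{WZ} proved this for pro-$p$ groups. It fails among the free factors of $\widehat F_4$.

\begin{cor}\label{stallings}
The group $\widehat F_4$ has an indecomposable free factor in which every open subgroup of index $2$ is a non-trivial free profinite product.
\end{cor}

The factors are obtained by prescribing the number of homomorphisms to every finite group $Q$. For $\widehat F_d$ this number is $|Q|^d$. We show that it can be multiplied by a constant $u_k$ for each composition factor $\Alt(k)$ of $Q$. Given positive rationals $u=(u_k)_{k\ge5}$, let $u(Q)$ be the product of the $u_k$ over the composition factors $\Alt(k)$ of $Q$, counted with multiplicity.

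\begin{thm}\label{existence}
There are absolute constants $N$ and $\varepsilon>0$ with the following property. Let $d\ge2$ be an integer, and suppose that
\begin{equation}\label{twist}
u_k=1\ \text{ for } k<N,\qquad |\log u_k|\le\varepsilon\ \text{ and }\ |\Alt(k)|^{d-1}u_k\in4\Z\ \text{ for all }k.
\end{equation}
Then there is a profinite group $G$ with $|\Hom(G,Q)|=|Q|^d\,u(Q)$ for every finite group $Q$.
\end{thm}

Reciprocal sequences cancel in a free product, and this yields the decompositions of $\widehat F_n$. The proof of Theorem \ref{existence} adds chief factors to a profinite group one at a time. We must show that the number of chief factors still needed is always non-negative and always an integer. Both points use the classification of finite simple groups. Counting epimorphisms by M\"obius inversion goes back to Hall \cite{Ha} and Gasch\"utz \cite{Ga}, and cancellation by counting homomorphisms to Lov\'asz \cite{Lo}. Describing a profinite group by the multiplicities of its simple quotients is the idea of Mel'nikov's classification \cite{Me1} of the normal subgroups of free profinite groups.

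Section 2 collects facts on counting homomorphisms and on finite simple groups. Section 3 describes the numerical invariants of free factors. Theorem \ref{existence} is proved in Section 4, and the remaining results in Section 5.

\bigskip
We follow \cite{RZ} for profinite groups. Homomorphisms are continuous, $\amalg$ is the free profinite product, $C_p$ is cyclic of order $p$, and $\mu$ is the M\"obius function of a subgroup lattice. A subgroup $H\le E$ is a \emph{supplement} to a normal subgroup $K$ if $HK=E$.

\section{Preliminary Results}

Write $h_G(Q)=|\Hom(G,Q)|$ for finite $Q$. Then $h_{A\amalg B}=h_Ah_B$. The number of epimorphisms $G\to Q$ is $\sum_{H\le Q}\mu(H,Q)h_G(H)$. A finitely generated profinite group is determined among all profinite groups by its finite quotients \cite[Section 3.2]{RZ}. So we have the following.

\begin{lem}\label{counting}
If $G$ is finitely generated and $h_G=h_{G'}$, then $G\cong G'$.
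\end{lem}

A \emph{lifting problem} for $G$ consists of a homomorphism $\varphi:G\to Q$ and an epimorphism of finite groups $E\to Q$. Its \emph{kernel} is the kernel $K$ of $E\to Q$, and a \emph{solution} is a homomorphism $G\to E$ lifting $\varphi$. Suppose that $\varphi$ is onto and that there are finitely many solutions. Then the number of surjective solutions is
\begin{equation}\label{mobius}
\sum_{H\le E,\ HK=E}\mu(H,E)\cdot\#\{\text{solutions with image in }H\}.
\end{equation}

We need a standard non-abelian form of Shapiro's lemma (cf. \cite{GK}). Let $U$ be open of index $m$ in $G$ and let $\Omega=G/U$. A homomorphism $\Phi:G\to Q\wr\Sym(\Omega)$ that induces the natural action on $\Omega$ gives a homomorphism $\psi:U\to Q$, by restricting to $U$ and taking the coordinate at $U\in\Omega$.

\begin{lem}\label{shapiro}
Every $\psi:U\to Q$ arises in this way. If $E\to Q$ is an epimorphism with kernel $J$, then each lift of $\psi$ to $E$ arises from exactly $|J|^{m-1}$ lifts of $\Phi$ to $E\wr\Sym(\Omega)$.
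\end{lem}

\begin{proof}
To give $\Phi$ is to give a map $c:G\times\Omega\to Q$ with $c(gh,\omega)=c(g,h\omega)c(h,\omega)$. Choose coset representatives $g_\omega$ with $g_U=1$, and put $q_\omega=c(g_\omega,U)$. Then
$$c(g,\omega)=q_{g\omega}\,\psi(g_{g\omega}^{-1}gg_\omega)\,q_\omega^{-1}.$$
Conversely, this formula defines such a map for any $\psi$ and any $m-1$ elements $q_\omega$, $\omega\neq U$. The same holds for $E$.
\end{proof}

The next theorem lists published consequences of the classification. Below, $S$ is a non-abelian finite simple group and $S\le X\le\Aut(S)$.

\begin{thm}\label{cfsg}
\begin{enumerate}
\item[(i)] $\Out(S)$ is soluble, and $|\Out(S)|\le|S|/30$ {\rm\cite{Q}}.
\item[(ii)] If $V$ is a faithful simple $\F_p[Q]$-module for a finite group $Q$, then $|H^1(Q,V)|<|V|$ {\rm\cite{AG}}.
\item[(iii)] If $D\ge2$ and a $D$-tuple generates $X/S$, then at least half of its $|S|^D$ lifts generate $X$ {\rm\cite{DVL,DL}}.
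\item[(iv)] $X$ has $O((\log|X|)^3)$ conjugacy classes of maximal subgroups {\rm\cite{GLT}}.
\item[(v)] Let $S$ be of Lie type, of rank $\ell$ over $\F_q$. Then $S$ embeds in $PGL_n(\overline\F_q)$ with $n=O(\ell)$, and $\log|X|=O(\ell^2\log q)$. Moreover $\ell\log q=O(\log[S:J])$ for every proper subgroup $J$ {\rm\cite[Chapter 5]{KL}}.
\end{enumerate}
\end{thm}

Let $a(J)$ be the number of composition factors $\Alt(k)$ of $J$ with $k\ge9$. These groups have non-abelian Sylow $2$- and $3$-subgroups, and they are not of Lie type.

\begin{lem}\label{linear}
If $J$ is a finite subgroup of $PGL_n(\overline\F_p)$, then $a(J)\le n$, and $J$ has no section $\Alt(k)$ with $k\ge9(n+1)$.
\end{lem}

\begin{proof}
Choose $r\in\{2,3\}$ with $r\ne p$. A Sylow $r$-subgroup of $J$ lifts to a monomial group, so it has an abelian normal subgroup of index at most $r^n$. Each composition factor of $J$ with non-abelian Sylow $r$-subgroups contributes a factor of at least $r$ to this index. This gives the first statement. For the second, use $\Alt(9)^{n+1}\le\Alt(9(n+1))$.
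\end{proof}

\begin{lem}\label{maximal}
Let $H$ range over the maximal subgroups of $X$ not containing $S$.
\begin{enumerate}
\item[(i)] There is an absolute constant $c_0\geq 1$ with $1+a(H\cap S)\le c_0\log[X:H]$.
\item[(ii)] $\sum_H[X:H]^{-3/2}\to0$ as $|S|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We may ignore finitely many $S$. We have $[X:H]=[S:H\cap S]$, and the conjugates of $H$ contribute at most $[X:H]^{-1/2}$ to the sum in (ii).

Let $S$ be of Lie type. Then (i) follows from Lemma \ref{linear} and Theorem \ref{cfsg}(v). If $P$ is the least index of a proper subgroup of $S$, then Theorem \ref{cfsg}(iv),(v) bound the sum by $O((\log P)^6P^{-1/2})$.

Let $S=\Alt(n)$ with $n$ large. An intransitive $H$ has $a(H\cap S)\le2$, and these subgroups contribute at most $\sum_{1\le j<n/2}\binom nj^{-1/2}$, which tends to $0$. A transitive $H$ has index at least $2^{n/2}$, by direct calculation if it is imprimitive and by Bochert's bound if it is primitive. Also $a(H\cap S)<n$, since $2^n\nmid n!$. By Theorem \ref{cfsg}(iv) these subgroups contribute $O((n\log n)^32^{-n/4})$.
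\end{proof}

\begin{lem}\label{centralizer}
There is $N_0$ such that, if $S$ is not alternating and $\sigma\in\Aut(S)$, then $C_S(\sigma)$ has no composition factor $\Alt(k)$ with $k\ge N_0$.
\end{lem}

\begin{proof}
By Lemma \ref{linear} we may assume that $S$ is classical of rank at least $5$. Then $S$ is normal in $\mathbf G^F$, where $\mathbf G$ is a simple algebraic group of adjoint type over $\overline\F_p$ and $F$ is a Steinberg endomorphism. Let $\phi$ be the standard Frobenius map of $\mathbf G$ over $\F_p$. We may regard $F$ and $\sigma$ as commuting elements of $\Aut_{\rm alg}(\mathbf G)\rtimes\langle\phi\rangle$. Apply Euclid's algorithm to their images in $\langle\phi\rangle\cong\Z$. This gives $\langle F,\sigma\rangle=\langle F',b\rangle$, with $F'$ a Steinberg endomorphism and $b$ an algebraic automorphism. Thus $C_S(\sigma)$ is normal in $\mathbf D^{F'}$, where $\mathbf D=C_{\mathbf G}(b)$.

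The composition factors of $(\mathbf D^\circ)^{F'}$ are cyclic or of Lie type. So it suffices to show that $\mathbf D$ is \emph{tame}, by which we mean that its component group has no section $\Alt(k)$ with $k\ge N_0$. Abelian groups are tame, and tameness passes to extensions. It also passes from an algebraic group $\mathbf E$ to a closed normal subgroup $\mathbf M$, because $(\mathbf M\cap\mathbf E^\circ)/\mathbf M^\circ$ is central in $\mathbf E^\circ/\mathbf M^\circ$.

Let $b=b_sb_u$ be the Jordan decomposition. By Steinberg \cite[\S8]{St}, applied to the simply connected cover, $\mathbf C=C_{\mathbf G}(b_s)^\circ$ is reductive and $C_{\mathbf G}(b_s)/\mathbf C$ is abelian. It remains to treat $C_{\mathbf C}(b_u)$. Let $\overline{\mathbf C}$ be the adjoint quotient of $\mathbf C$. The map $C_{\mathbf C}(b_u)\to C_{\overline{\mathbf C}}(b_u)$ has central kernel. Its image is normal, being the kernel of a homomorphism to $Z(\mathbf C)/[Z(\mathbf C),b_u]$.

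Finally, $C_{\overline{\mathbf C}}(b_u)$ is a direct product of centralizers of unipotent automorphisms of simple adjoint groups, one for each orbit of $b_u$ on the simple factors. The component group of such a centralizer is a $2$-group in the classical cases, and has bounded order in the exceptional and triality cases (\cite{Sp}; see also \cite{LS,LLS}). So this product is tame when $N_0$ is large.
\end{proof}

\section{$w$-free groups}

\begin{deff}
A \emph{weight} is a function $w$ from isomorphism classes of finite groups to positive integers such that $w(E)=w(K)w(E/K)$ whenever $K\lhd E$. Its \emph{reduced weight} is $t(Q)=w(Q)/|Q|$. A profinite group is \emph{$w$-free} if every lifting problem with kernel $K$ has exactly $w(K)$ solutions.
\end{deff}

A weight is determined by its values on simple groups. If $G$ is $w$-free then $w=h_G$. The group $\widehat F_n$ is $w$-free for $w(Q)=|Q|^n$.

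\begin{prop}\label{factors}
Let $G$ be $w$-free.
\begin{enumerate}
\item[(i)] An open subgroup of index $m$ is $w'$-free, where $w'$ has reduced weight $t^m$.
\item[(ii)] If $G=A\amalg B$, then $h_A$ is a weight and $A$ is $h_A$-free.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{shapiro}, a problem for the subgroup with kernel $J$ has $w(J^m)/|J|^{m-1}=|J|t(J)^m$ solutions. This proves (i).

For (ii), take a problem for $A$ with kernel $K$, and extend it to $G$ by the trivial homomorphism on $B$. If the first problem has $x$ solutions, the second has $x\,h_B(K)$. Hence $x=w(K)/h_B(K)=h_A(K)$. It follows that $h_A(E)=h_A(K)h_A(E/K)$.
\end{proof}

For a $w$-free group $G$ write $w(C_p)=p^{d_p(G)}$.

\begin{lem}\label{basic}
Let $G$ be a non-trivial $w$-free group.
\begin{enumerate}
\item[(i)] $d_p(G)\ge1$ for all $p$, and $t$ takes integer values.
\item[(ii)] If $d_p(G)=1$ for all $p$, then $G\cong\widehat\Z$.
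\item[(iii)] Suppose that $d_p(G)=1$ for some $p$ and that $t(Q)\le|Q|$ for all $Q$. Then $t(\Sym(j))\le(2p)^j$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $Q\ne1$ be a finite quotient of $G$ and let $V=\F_p[Q]$. The map $G\to Q$ has more than one lift to $V\rtimes Q$, so $d_p(G)\ge1$. An epimorphism onto $C_p$ lifts to an epimorphism onto any cyclic $p$-group. So $G$ has open subgroups of every index $m$. Hence $|J|t(J)^m$ is an integer for all $m$ and $J$, and therefore $t(J)$ is an integer.

For (ii) and (iii), note that if $d_p(G)=1$, then every open subgroup has exactly $p$ homomorphisms to $C_p$. So the finite quotients of open subgroups of $G$ have cyclic Sylow $p$-subgroups.

(ii) All Sylow subgroups of finite quotients of $G$ are cyclic, so these quotients are soluble. On soluble groups $h_G=h_{\widehat\Z}$. Thus $G$ and $\widehat\Z$ have the same finite quotients.

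(iii) Choose $H\le\Sym(j)$ minimal with $t(H)=t(\Sym(j))$. An open subgroup of index $m$ has
$$\sum_{H'\le H}\mu(H',H)\,|H'|\,t(H')^m$$
epimorphisms onto $H$. Only $H'=H$ has $t(H')=t(H)$, so this function of $m$ is not identically zero. Hence $H$ has cyclic Sylow $p$-subgroups, and so it has no composition factor $\Alt(k)$ with $k>2p$. By \cite[Corollary 1.5]{Ma}, a permutation group of degree $j$ with this property has order at most $(2p)^{j-1}$. Now use $t(H)\le|H|$.
\end{proof}

\begin{cor}\label{indecomposable}
Let $G$ be a non-trivial $w$-free group. Suppose that $p$ divides $|Q|$ but not $t(Q)$, for some finite group $Q$ and some prime $p$. Then every open subgroup of $G$ is indecomposable.
\end{cor}

\begin{proof}
Open subgroups are non-trivial, since $G$ is infinite. Suppose that one of index $m$ is $A\amalg B$ with $A,B\ne1$. Then $t(Q)^m=|Q|\,t_A(Q)\,t_B(Q)$, where the reduced weights $t_A$ and $t_B$ take integer values. This is a contradiction.
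\end{proof}

\section{Constructing $w$-free groups}

Put $\varepsilon=1/(2c_0)$. Choose $N\ge\max(9,N_0)$ such that the sum in Lemma \ref{maximal}(ii) is at most $1/2$ whenever $|S|\ge|\Alt(N)|$. Fix $d\ge2$ and $u$ satisfying \eqref{twist}, and put
$$w(Q)=|Q|^du(Q),\qquad t(Q)=|Q|^{d-1}u(Q).$$
Then $w$ is a weight, $t$ takes integer values, and $t(S)\ge|S|/2$ for every non-abelian simple group $S$. We construct a $w$-free group.

Call a finite group $L$ \emph{monolithic} if it has a unique minimal normal subgroup $K$ and $K$ is non-abelian. Following \eqref{mobius}, put
$$e(L)=\sum_{H\le L,\ HK=L}\mu(H,L)\,w(H\cap K).$$

\begin{deff}
A profinite group $G$ is \emph{bounded} if
\begin{enumerate}
\item[(a)] $|Z^1(G,V)|\le|V|^d$ for every finite simple $G$-module $V$;
\item[(b)] for every monolithic $L$, each epimorphism $G\to L/K$ lifts to at most $\max(0,e(L))$ epimorphisms $G\to L$.
\end{enumerate}
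\end{deff}

Consider a problem in which $G\to E/K$ is onto and $K$ is a minimal normal subgroup of $E$. If $K$ is abelian, the solutions correspond to $Z^1(G,K)$, provided that there is one. If $K$ is non-abelian, then $L=E/C_E(K)$ is monolithic and $E$ is the fibre product of $E/K$ and $L$ over $L/K$. So the solutions correspond to those of the induced problem for $L\to L/K$.

\begin{lem}\label{zorn}
There is a bounded group $G$ such that every epimorphism from a bounded group onto $G$ is an isomorphism.
\end{lem}

\begin{proof}
By the preceding paragraph and induction on $|E|$, a bounded group has finitely many epimorphisms onto each finite group $E$. So it has countably many open normal subgroups. The trivial group is bounded. So is the limit of a chain of epimorphisms of bounded groups, since finitely many cocycles or homomorphisms always factor through one term. If the lemma failed, we could build a tower of length $\omega_1$ of non-injective epimorphisms. Its limit would be bounded and would have uncountably many open normal subgroups.
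\end{proof}

We fix such a group $G$ for the rest of the section.

\begin{lem}\label{extension}
Let $\widetilde G\to G$ be an epimorphism whose kernel $M$ is a finite minimal normal subgroup.
\begin{enumerate}
\item[(i)] Condition (a) holds for $\widetilde G$ and a simple module $V$, except possibly when the extension splits and $V\cong M$. In that case
$$|Z^1(\widetilde G,V)|=|Z^1(G,V)|\cdot|\End_G(V)|.$$
\item[(ii)] Let $f:\widetilde G\to L$ be an epimorphism onto a monolithic group with minimal normal subgroup $K$. Then either $f(M)=1$, or $f$ maps $M$ isomorphically onto $K$ and $\ker f=C_{\widetilde G}(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $C$ be the kernel of the action on $V$. Suppose first that $M\not\le C$. Then $[M,C]=1$ and $V^M=0$, so $\Hom_{\widetilde G}(C,V)=0$. Hence $H^1(\widetilde G,V)=H^1(\widetilde G/C,V)$, and Theorem \ref{cfsg}(ii) gives $|Z^1(\widetilde G,V)|<|V|^2$.

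If $M\le C$, use the exact sequence
$$0\to Z^1(G,V)\to Z^1(\widetilde G,V)\to\Hom_{\widetilde G}(M,V).$$
A cocycle that is non-zero on $M$ maps $M$ isomorphically onto $V$, and its zero set is a complement to $M$. Conversely, if the extension splits, the last map is onto.

(ii) This follows from the minimality of $M$ and from $C_L(K)=1$.
\end{proof}

\begin{prop}\label{soluble}
Every lifting problem for $G$ with soluble kernel $K$ has $|K|^d$ solutions. If $U\le G$ is open of index $m$, then every finite soluble quotient of $U$ is generated by $1+m(d-1)$ elements.
\end{prop}

\begin{proof}
Let $V$ be a finite simple $G$-module. By Lemma \ref{extension}, a non-split extension of $G$ by $V$ would be bounded. Hence $H^2(G,V)=0$. Both $V$ and $Z^1(G,V)$ are vector spaces over $\End_G(V)$. So if $|Z^1(G,V)|<|V|^d$, then $V\rtimes G$ would be bounded. Hence $|Z^1(G,V)|=|V|^d$.

The first statement now follows by induction on $|K|$. Replace $Q$ by the image of $G$, and lift along a minimal normal subgroup at a time. By Lemma \ref{shapiro}, $h_U(Q)=|Q|^{1+m(d-1)}$ for soluble $Q$. So $U$ has the same finite soluble quotients as the free group of rank $1+m(d-1)$.
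\end{proof}

Suppose that $G$ is not $w$-free. Choose a problem whose number of solutions differs from $w(K)$, with $|K|$ least. We may assume that $\varphi:G\to Q$ is onto. Then $K$ is a minimal normal subgroup, since otherwise we could lift in two steps. It is non-abelian by Proposition \ref{soluble}. So we may assume that the problem is
$$\varphi:G\twoheadrightarrow L/K,\qquad L\to L/K,$$
with $L$ monolithic. Write $K=S^\Omega$ with $S$ simple and $|\Omega|=m$. We regard $L$ as a subgroup of $\Aut(K)=\Aut(S)\wr\Sym(\Omega)$ that is transitive on $\Omega$. Let $\X$ be the set of solutions, which is finite, and put
$$\delta=w(K)-|\X|\ne0.$$

A proper supplement $H$ to $K$ has $|H\cap K|<|K|$, so exactly $w(H\cap K)$ solutions have image in $H$. By \eqref{mobius},
\begin{equation}\label{deficit}
\text{the number of surjective solutions is } e(L)-\delta.
\end{equation}
By Lemma \ref{shapiro} and the choice of $K$, we also know the following.

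\begin{itemize}
\item[$(*)$] If $U'\le G$ is open of index $m'$ and $|J|^{m'}<|K|$, then every lifting problem for $U'$ with kernel $J$ has $|J|\,t(J)^{m'}$ solutions.
\end{itemize}

\begin{prop}\label{positive}
$\delta\ge0$.
\end{prop}

\begin{proof}
If there is a surjective solution, this follows from (b) and \eqref{deficit}. So assume that there is none.

Let $U\le G$ be the stabilizer of a simple factor $S_1\cong S$ of $K$. Let $\psi:U\to\Out(S)$ be the homomorphism given by $\varphi$, and let $X\le\Aut(S)$ be the preimage of $\psi(U)$. Let $\Y$ be the set of lifts $\rho:U\to X$ of $\psi$. The group $L$ is the full preimage of $L/K\le\Out(S)\wr\Sym(\Omega)$. So by Lemma \ref{shapiro} each $\rho\in\Y$ is the action on $S_1$ given by some $f\in\X$, and $|\X|=|S|^{m-1}|\Y|$. We must show that
$$|\Y|\le T:=|S|\,t(S)^m.$$

\medskip\noindent\emph{Step 1. At most $T/2$ elements of $\Y$ are not surjective.}

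Suppose first that $|S|<|\Alt(N)|$. Then $u=1$ on the subgroups of $S$, and $T=|S|^D$ with $D=1+m(d-1)\geq 2$. By $(*)$, there are $|H\cap S|^D$ lifts into each proper supplement $H$ to $S$ in $X$. By Proposition \ref{soluble}, some $D$-tuple generates $X/S$. Apply \eqref{mobius} to $U$ and to $\widehat F_D$. It shows that the number of non-surjective $\rho$ equals the number of non-generating lifts of this tuple. This is at most $T/2$ by Theorem \ref{cfsg}(iii).

Now let $|S|\ge|\Alt(N)|$. A non-surjective $\rho$ has image in a maximal subgroup $H$ of $X$ not containing $S$. Put $J=H\cap S$. By Lemma \ref{maximal}(i),
$$\frac{t(J)}{t(S)}\le[X:H]^{-1}\exp\big(\varepsilon(1+a(J))\big)\le[X:H]^{-1/2}.$$
By $(*)$, at most $T\,[X:H]^{-3/2}$ lifts have image in $H$. The sum over all $H$ is at most $T/2$, by the choice of $N$.

\medskip\noindent\emph{Step 2. At most $2T/15$ elements of $\Y$ are surjective.}

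Let $\rho$ be surjective. Let it arise from $f\in\X$, and put $H=f(G)\neq L$. The projection of $H\cap K$ to $S_1$ is normalized by $X$, so it is trivial or equal to $S_1$. We shall use that $t(S)\ge30$ and $|\Out(S)|\le t(S)/15$.

Suppose that the projection is trivial. Then $H\cap K=1$ by transitivity, so $\rho$ factors through $\varphi(U)$. Since $X$ has no non-trivial soluble normal subgroup, $\rho$ even factors through the image $Q_1$ of $U$ in $\Sym(\Omega)$. In particular $m\ge2$. The kernel of $Q_1\to X$ is the centralizer of a non-abelian factor in a fixed chief series of $Q_1$. There are fewer than $m$ such factors, as $2^m\nmid m!$. Each kernel belongs to at most $|\Aut(S)|$ maps. So this case accounts for at most $m|S||\Out(S)|\le T/15$ lifts.

Suppose that the projection is onto. Then $H\cap K$ is a proper subdirect product in $S^\Omega$. Hence it is a product of diagonal subgroups, over an $H$-invariant partition of $\Omega$ into blocks of size greater than $1$. The stabilizer in $G$ of the block containing $S_1$ acts on the corresponding diagonal subgroup, and this action extends $\rho$. Thus $\rho$ extends to $U'=\langle U,g\rangle$ for some $g\notin U$. There are at most $m-1$ such subgroups $U'$, each of index at most $m/2$. The map $\psi$ extends to each in at most $|\Out(S)|$ ways. By $(*)$, this case accounts for at most
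$$(m-1)\,|\Out(S)|\,|S|\,t(S)^{m/2}\le T/15$$
lifts. The two steps give $|\Y|\le T$.
\end{proof}

Let $\Gamma=\{b\in\Aut(K)\mid[b,L]\le K\}$. This is the group of automorphisms of $L$ that are trivial on $L/K$, and it contains $K$.

\begin{prop}\label{integral}
$|\Gamma|$ divides $\delta$.
\end{prop}

\begin{proof}
Let $r$ be a prime, and let $R$ be the preimage in $\Gamma$ of a Sylow $r$-subgroup of $\Gamma/K$. It suffices to show that $|R|$ divides $\delta$. On $\Omega$, the group $R$ commutes with the transitive group $L$, so it induces a semiregular $r$-group.

The group $R$ acts on $\X$ by conjugation. An element $b\ne1$ fixes exactly the solutions with image in $C_L(b)$. If $C_L(b)K=L$, there are $w(C_K(b))$ of these, because $C_K(b)\ne K$. Otherwise there are none. The condition $C_L(b)K=L$ says that the $K$-conjugacy class of $b$ is $L$-invariant. The total number of fixed points of the elements of $R$ is divisible by $|R|$. Therefore
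$$\delta\equiv\sum_{b\in R,\ C_L(b)K=L}w(C_K(b))=|K|\,\Sigma(t)\pmod{|R|},\qquad\Sigma(t)=\sum_{[b]}t(C_K(b)),$$
where $[b]$ ranges over the $L$-invariant $K$-classes in $R$. We must show that $[R:K]$ divides $\Sigma(t)$. Put $t_0(Q)=|Q|^{d-1}$.

\medskip\noindent\emph{Step 1. $[R:K]$ divides $\Sigma(t_0)$.}

Let $\Omega_1,\ldots,\Omega_j$ be the orbits of $R$, and let $K_i=S^{\Omega_i}$. Let $L_1$ be the group induced on $K_1$ by the stabilizer of $\Omega_1$ in $L$. On $\Omega_1$ it centralizes a regular $r$-group, so it induces an $r$-group. As $\Out(S)$ is soluble, so is $L_1/K_1$. This group is a quotient of an open subgroup of index $j$ in $G$. By Proposition \ref{soluble} it has a generating $D$-tuple, where $D=1+j(d-1)$.

The group $R$ acts by conjugation on the set of lifts of this tuple to $L_1$. Let $b_1$ be the restriction of $b\in R$ to $K_1$. Then $b$ fixes $|C_{K_1}(b_1)|^D$ lifts if the $K_1$-class of $b_1$ is $L_1$-invariant, and none otherwise. So the total number of fixed points is
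$$|K|\sum_{\bar b\in R/K}\ \sum_{[b_1]}|C_{K_1}(b_1)|^{j(d-1)}.$$
Here $[b_1]$ ranges over the $L_1$-invariant $K_1$-classes in the restriction of the coset $\bar b$.

A $K$-class in $\bar b$ is a $j$-tuple of $K_i$-classes, and $L$ permutes the coordinates transitively. Hence the classes $[b_1]$ correspond bijectively to the $L$-invariant $K$-classes $[b]$ in $\bar b$, and $C_K(b)\cong C_{K_1}(b_1)^j$. The displayed number is therefore $|K|\Sigma(t_0)$, and it is divisible by $|R|$.

\medskip
For any $b$, the group $C_K(b)$ is a direct product of groups $C_S(\sigma)$ with $\sigma\in\Aut(S)$, one for each cycle of $b$ on $\Omega$. By Lemma \ref{centralizer}, $\Sigma(t)=\Sigma(t_0)$ unless $S=\Alt(k)$ with $k\ge N$. So assume that we are in this case. Let $\tau\in\Sym(k)$ be a transposition. Then $\Aut(K)=K\rtimes W$ with $W=\langle\tau\rangle\wr\Sym(\Omega)$. Accordingly $L=K\rtimes L'$ and $R=K\rtimes R'$, where $L'$ and $R'$ are commuting subgroups of $W$. For $b\in R'$, all cycles of $b$ on $\Omega$ have the same length $o(b)$.

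\medskip\noindent\emph{Step 2. The case $r\ne2$.}

By Sylow's theorem we may conjugate in $W$ and assume that $R'\le\Sym(\Omega)$. Identify the conjugacy classes of $K$ with the functions from $\Omega$ to the set of classes of $S$. For $b\in R'$, the map $x\mapsto x^{o(b)}$ induces a bijection from the $K$-classes in $Kb$ to the $b$-invariant classes of $K$. This bijection is $L'$-equivariant.

Let $\kappa$ be an $L'$-invariant class of $K$. It is determined by its value at one point of $\Omega$, and its values lie in a single $\langle\tau\rangle$-orbit. So the $R'$-orbit of $\kappa$ has at most two elements. Since $|R'|$ is odd, $R'$ fixes $\kappa$. Let $t_\kappa=t(C_S(y))$, where $y$ lies in any value of $\kappa$. Then
$$\Sigma(t)=\sum_\kappa\ \sum_{b\in R'}t_\kappa^{\,m/o(b)}.$$
The inner sum is the total number of fixed points of $R'$ on the colourings of $\Omega$ with $t_\kappa$ colours. So it is divisible by $|R'|$.

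\medskip\noindent\emph{Step 3. The case $r=2$.}

The kernel of $R'$ on $\Omega$ lies in $\langle\tau\rangle^\Omega$ and commutes with the transitive group $L'$, so it has order at most $2$. Hence $|R'|\le2m$.

For $b\in R'$, let $\Delta(b)$ be the contribution of the classes in $Kb$ to $\Sigma(t)-\Sigma(t_0)$, and write $o=o(b)$. If $x\in Kb$ has an $L$-invariant class, then $C_L(x)$ is transitive on $\Omega$. So $C_K(x)\cong C^{m/o}$ for some group $C$. If $u(C)\ne1$, then $4$ divides both $t(C)$ and $t_0(C)$, by \eqref{twist}. Thus $4^{m/o}$ divides $\Delta(b)$.

Raising to a power coprime to $|R|$ is a bijection of $R$ that commutes with conjugation and preserves centralizers. So $\Delta$ is constant on the generators of $\langle b\rangle$. The number of these generators is a power of $2$, and it is at least $o/2$. Their total contribution is thus divisible by a power of $2$ that is at least $(o/2)4^{m/o}\ge2m$. Summing over the cyclic subgroups of $R'$ gives $\Sigma(t)\equiv\Sigma(t_0)\pmod{|R'|}$. Now apply Step 1.
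\end{proof}

{\it Proof of Theorem \ref{existence}}. Suppose that $G$ is not $w$-free, and keep the notation above. By Propositions \ref{positive} and \ref{integral}, $\delta\ge|\Gamma|$. Let $\widetilde G$ be the fibre product of $G$ and $L$ over $L/K$, with projection $\pi:\widetilde G\to L$. The kernel $M\cong K$ of $\widetilde G\to G$ is a non-abelian minimal normal subgroup. By Lemma \ref{extension}(i), $\widetilde G$ satisfies (a).

By Lemma \ref{extension}(ii), an epimorphism from $\widetilde G$ onto a monolithic group either factors through $G$ or has kernel $C_{\widetilde G}(M)=\ker\pi$. In the second case it is, up to isomorphism of the target, $\beta\pi$ for some $\beta\in\Aut(L)$. So the only counts in (b) that change are those for $L$ and the maps $\bar\beta\varphi$, where $\bar\beta$ is the automorphism of $L/K$ induced by $\beta$. By \eqref{deficit}, each of them rises from $e(L)-\delta$ to $e(L)-\delta+|\Gamma|\le e(L)$.

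Thus $\widetilde G$ is bounded, contrary to the choice of $G$. Hence $G$ is $w$-free, and in particular $h_G=w$. \qed

\medskip
We write $F(d,u)$ for the $w$-free group just constructed.

\section{Grushko decompositions}

{\it Proof of Theorem \ref{main}}. Let $\widehat F_n=A_1\amalg\cdots\amalg A_k$ be a Grushko decomposition. By Proposition \ref{factors}, each $A_i$ is $h_{A_i}$-free; let $t_i$ be its reduced weight. We have
$$\sum_i d_p(A_i)=n\ \text{ for all }p,\qquad\prod_i t_i(Q)=|Q|^{n-k}\ \text{ for all }Q.$$
By Lemma \ref{basic}, $k\le n$, and if $k=n$ then all $A_i\cong\widehat\Z$. Clearly $k\ge2$ if $n\ge2$.

Suppose that $k=n-1$. Then $\prod t_i(Q)=|Q|$, so $t_i(Q)\le|Q|$ for all $i$. If for every $i$ there were a prime $p$ with $d_p(A_i)=1$, then Lemma \ref{basic}(iii) would bound $j!$ by an exponential function of $j$. So some factor, say $A_1$, has $d_p(A_1)\ge2$ for all $p$. The other factors then have $d_p=1$ for all $p$, so they are isomorphic to $\widehat\Z$. Hence $h_{A_1}(Q)=|Q|^2$ and $A_1\cong\widehat F_2$, which is decomposable. This contradiction proves that the condition on $k$ is necessary.

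The case $k=n$ clearly occurs. Let $2\le k\le n-2$, and write $n-(k-2)=d+d'$ with $d,d'\ge2$. For a prime $q$ put $b_q=\lfloor\sqrt q\rfloor^2$. Then $q\nmid b_q$, and $b_q/q\to1$ as $q\to\infty$. Also $\lfloor\sqrt q\rfloor^{\lfloor\sqrt q\rfloor}$ divides $q!$. So all sufficiently large primes $q$ satisfy
$$q\ge N,\qquad n\,|\log(b_q/q)|\le\varepsilon,\qquad4b_q^{\,n}\ \text{ divides }\ |\Alt(q)|.$$
Partition these primes into two non-empty sets $P$ and $P'$. Define
$$u_q=(b_q/q)^{d-1}\ \ (q\in P),\qquad u_q=(q/b_q)^{d'-1}\ \ (q\in P'),$$
and let all other terms of $u$ be $1$. Then $(d,u)$ and $(d',u^{-1})$ both satisfy \eqref{twist}. Put $A=F(d,u)$ and $B=F(d',u^{-1})$. We have $h_{A\amalg B}(Q)=|Q|^{d+d'}$. By Lemma \ref{counting},
$$\widehat F_n\cong A\amalg B\amalg\underbrace{\widehat\Z\amalg\cdots\amalg\widehat\Z}_{k-2}.$$

For $q\in P$, the reduced weight of $A$ at $\Alt(q)$ is $(|\Alt(q)|\,b_q/q)^{d-1}$, which is prime to $q$. By Corollary \ref{indecomposable}, every open subgroup of $A$ is indecomposable. The same holds for $B$, using $q\in P'$, and for $\widehat\Z$. Finally, $h_A$ determines $P$, so we obtain $2^{\aleph_0}$ inequivalent decompositions. \qed

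\bigskip
{\it Proof of Theorem \ref{completion}}. By \cite[Lemma 4.3 and the proof of Corollary 1.2]{BPZ}, each $\widehat G_i$ fixes a vertex whenever it acts on a profinite tree with trivial edge stabilizers. So whenever $\widehat G_i$ lies in a free profinite product of finitely many groups, it is conjugate into one of them. In particular $\widehat G_i$ is indecomposable, and the decompositions in the statement are Grushko decompositions.

Conversely, let $\widehat G=A_1\amalg\cdots\amalg A_k$ be a Grushko decomposition. For each $i$ choose a conjugate of $\widehat G_i$ lying in some $A_j$. This partitions $\{1,\ldots,s\}$ into sets $I_1,\ldots,I_k$, possibly empty. Let $P_j$ be the quotient of $A_j$ by the closed normal subgroup generated by the chosen conjugates of the $\widehat G_i$ with $i\in I_j$.

Factoring all the $\widehat G_i$ out of $\widehat G$ gives
$$P_1\amalg\cdots\amalg P_k\cong\widehat F_n.$$
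Factoring out only those with $i\notin I_j$ gives
$$A_j\amalg\coprod_{l\ne j}P_l\ \cong\ \coprod_{i\in I_j}\widehat G_i\amalg\widehat F_n.$$
Count homomorphisms to finite groups and cancel $\prod_{l\ne j}h_{P_l}$. Lemma \ref{counting} then gives $A_j\cong\coprod_{i\in I_j}\widehat G_i\amalg P_j$. As $A_j$ is indecomposable, either $I_j=\{i\}$, $P_j=1$ and $A_j\cong\widehat G_i$, or $I_j=\emptyset$ and $A_j=P_j$. The factors of the second kind form a Grushko decomposition of $\widehat F_n$. The last assertion follows from Theorem \ref{main}. \qed

\bigskip
{\it Proof of Corollary \ref{stallings}}. Let $k-1$ be a sufficiently large power of $2$. Put $u_k=k/(k-1)$, and let all other terms of $u$ be $1$. Then $u$, $u^{-1}$ and $u^2$ satisfy \eqref{twist} with $d=2$. Let $A=F(2,u)$. By Lemma \ref{counting}, $A\amalg F(2,u^{-1})\cong\widehat F_4$.

Suppose that $A$ were a free profinite product of two non-trivial groups. Since $d_p(A)=2$ for all $p$, both would be $\widehat\Z$, by Lemma \ref{basic}. This is impossible, because $h_A(\Alt(k))\ne|\Alt(k)|^2$. So $A$ is indecomposable.

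If $U\le A$ is open of index $2$, then $h_U(Q)=|Q|^3u(Q)^2$ by Proposition \ref{factors}. Hence $U\cong F(2,u^2)\amalg\widehat\Z$. \qed

\end{document}
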